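\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\title{Long Random Matrix Products: Bulk Universality and Singular Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local eigenvalue statistics in the bulk of a product of $M$ independent $n\times n$ iid random matrices are those of the Ginibre ensemble for all $1\le M\le n/(\log n)^{C}$, provided that one factor is genuinely complex. For real factors we prove the corresponding statement around real points. No moment matching is needed. Finite variance suffices when $M$ is bounded, and $\E|\xi|^2\log^8(2+|\xi|)<\infty$ suffices in general. The range of $M$ and the moment assumption are both optimal up to logarithms. Kopel, O'Rourke and Vu treated fixed $M$, for subgaussian entries with four matching moments.

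There are two main ingredients. One is a local law for the singular values of a long product. The other is an approximate conservation law for the kernel of a matrix pencil whose rows are imposed one at a time.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Ginibre \cite{Gin} computed the eigenvalue correlations of a Gaussian matrix with no symmetry. One may ask how much of his answer survives when the entries are no longer Gaussian, or when the matrix is replaced by a long product. We make both changes at once.

\begin{definition}
An \emph{iid matrix} with \emph{atom} $\xi$ is an $n\times n$ matrix whose entries are independent copies of $\xi/\sqrt n$, where $\E\xi=0$ and $\E|\xi|^2=1$. It is \emph{genuinely complex} if the law of $\xi$ is not supported on a line in $\C$.
\end{definition}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of a product $X_1\cdots X_M$ of independent iid matrices. For fixed $M$ their limiting density is $(M\pi)^{-1}|z|^{2/M-2}$ on the unit disc \cite{GT,OS}, and this persists on mesoscopic scales \cite{Nem,GNT}. For complex Gaussian factors the microscopic statistics in the bulk are those of a single Ginibre matrix. This is due to Akemann and Burda \cite{AB} for fixed $M$, and to Liu and Wang \cite{LW} for $M=o(n)$. Liu and Wang also showed that a different limit appears when $M$ is proportional to $n$.

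Kopel, O'Rourke and Vu \cite{KOV} proved local universality for fixed $M$, assuming subgaussian entries and four matching moments. This extended a theorem of Tao and Vu \cite{TVloc}. Chaudhuri, Jain and Pillai \cite{CJP} allowed subexponential entries which need not be identically distributed, still with four matching moments. For $M=1$ the matching condition was removed by Maltsev and Osman \cite{MO} in the complex case, and by Osman \cite{Oreal} and Dubova and Yang \cite{DY} in the real case. Osman \cite{Osparse} then showed that $4+\varepsilon$ moments suffice for a single complex matrix.

We remove the matching condition for products, lower the moment assumption to essentially two moments, and let $M$ grow almost linearly. For $z_0\ne0$ put
\[
\rho=\frac nM|z_0|^{2/M},\qquad \Xi_n=\sum_{i=1}^n\delta_{\sqrt\rho\,(\lambda_i/z_0-1)} .
\]
Let $\mathrm{Gin}_\C$ be the determinantal process with kernel $\pi^{-1}e^{w\bar w'-(|w|^2+|w'|^2)/2}$. Let $\mathrm{Gin}_\R$ be the Pfaffian process of real and complex points which is the limit of the real Ginibre ensemble around a real point of the bulk \cite{BS}.

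\begin{theorem}\label{main}
There is an absolute constant $C_0$ for which the following holds. Let
\[
1\le M=M_n\le n/(\log n)^{C_0},
\]
and let $X_1,\dots,X_M$ be independent iid matrices whose atom distributions belong to a fixed finite set. If $M_n$ is unbounded, assume that each atom satisfies $\E|\xi|^2\log^8(2+|\xi|)<\infty$. Fix $\tau\in(0,1/2)$, and let $z_0=z_0(n)$ satisfy $\tau\le|z_0|^{2/M}\le1-\tau$.
\begin{enumerate}
\item If at least one factor is genuinely complex, then $\Xi_n\to\mathrm{Gin}_\C$ in distribution.
\item If all factors are real and $z_0$ is real, then $\Xi_n\to\mathrm{Gin}_\R$ in distribution.
\end{enumerate}
The topology is that of vague convergence. If $M_n$ is bounded, then in both cases all correlation functions converge as well, when tested against continuous compactly supported functions.
\end{theorem}

Two remarks are in order. First, by \cite{LW} the conclusion fails for $M\asymp n$, and a second moment is needed even to normalize the factors. Only logarithms can therefore be gained in the two hypotheses. We do not know how to remove them.

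Second, for fixed $M$ the $M$-th root process of \cite{KOV}, seen from a point of the bulk, is the image of $\Xi_n$ under an asymptotically linear map. Their theorems also give a polynomial rate and allow several distant centers, including non-real centers for real matrices. Theorem \ref{main} does not address these points.

The main obstacle for long products is the density $\rho$ itself. An annulus of bounded modulus holds only about $n/M$ eigenvalues, and each of the $M$ factors can displace them. For an invertible matrix $T$ with singular values $\sigma_i$, define
\begin{equation}\label{defr}
\mathfrak n_T(y)=\sum_{i=1}^n\frac{\sigma_i^2}{\sigma_i^2+e^y},\qquad
r_T(k)=\mathfrak n_T^{-1}(k)+\log\frac kn\quad(0<k<n).
\end{equation}
Thus $r_T$ is a smoothed quantile function for the logarithms of the singular values. We determine its derivative.

\begin{theorem}\label{sing}
Let $M$ and the factors, real or complex, satisfy the growth and moment hypotheses of Theorem \ref{main}, and let $T=X_2\cdots X_M$. With overwhelming probability, uniformly for $\tau n\le k\le(1-\tau)n$,
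\[
r_T(k)=M\log(1-k/n)+o(M),\qquad r_T'(k)=-(1+o(1))\frac{M}{n-k}.
\]
\end{theorem}

The proof rests on the approximate identity $r_{T_1XT_2}\approx r_{T_1}+r_{T_2}$, a finite form of the multiplicativity of the $S$-transform (see \cite{HL}). We apply it along a binary tree and differentiate at every level, so that only $\log M$ errors accumulate. This is in the spirit of the multiscale arguments of Goldstein and Schlag \cite{GS}.

Theorem \ref{main} then follows the three-step strategy of \cite{EPRSY}, as does \cite{MO}, applied to a single factor. Our local law uses the random characteristics of von Soosten and Warzel \cite{vSW}, after conditioning on the large entries as in Aggarwal \cite{Agg}. For a factor with a Gaussian component we use no formula for the correlation functions. We reduce instead to a small matrix of Gaussian analytic functions, of the kind studied by Krishnapur \cite{Kri}.

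Section \ref{secnot} fixes notation. Section \ref{secll} contains the local law, and Section \ref{secsing} proves Theorem \ref{sing}. Section \ref{secg} treats a factor with a Gaussian component, and Section \ref{secmain} removes that component.

\section{Notations}\label{secnot}

We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. Constants may depend on $\tau$ and on the atoms. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O_A(n^{-A})$ for every $A$, uniformly in the deterministic data. A statement containing $o(1)$ holds w.o.p. if it does so for each fixed tolerance.

We write $|x|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. The singular values are $\sigma_1\le\sigma_2\le\cdots$, and $A^+$ is the pseudoinverse. A \emph{standard Gaussian} matrix over $\F\in\{\R,\C\}$ has independent entries of variance one. For an $n\times n$ matrix $Y$ let
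\[
H_Y(u)=\tfrac1n\Tr(YY^*+u)^{-1},\quad s(Y,\eta)=\eta H_Y(\eta^2),\quad\Phi(Y,\eta)=\log\det(YY^*+\eta^2),
\]
\[
R(Y,\eta)=\left(\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}-\ii\eta\right)^{-1},\qquad R_{xy}=x^*Ry .
\]
Both diagonal blocks of $R$ have trace $\ii ns$, and $|Rx|^2=|R^*x|^2=\operatorname{Im}R_{xx}/\eta$. Moreover,
\begin{equation}\label{H}
-H_Y'\ge H_Y^2,\qquad uH_Y(u)\text{ is nondecreasing},
\end{equation}
\begin{equation}\label{reg}
0\le\Phi(Y,\eta)-\Phi(Y,0)\le n\eta\,s(Y,\eta)\bigl(1+\log(1+\eta^2/\sigma_1(Y)^2)\bigr).
\end{equation}

Throughout,
\[
g=n/M\ge(\log n)^{C_0},\qquad\epsilon^2=n^{-1/2}+\max_\xi\E|\xi|^2\mathbf 1_{\{|\xi|>n^{1/5}\}},
\]
where the maximum is over the atoms. The moment hypothesis gives
\begin{equation}\label{eps}
\epsilon\log^4(2M)\to0 .
\end{equation}
An iid matrix, whose atom may now depend on $n$, is \emph{admissible} if $\E|\xi|^2\mathbf 1_{\{|\xi|>n^{1/4}\}}\lesssim\epsilon^2$. We take $C_0$ large enough that each power of $g$ below dominates the accompanying powers of $\log n$.

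Besides the standard inequalities of Anderson, Bernstein (also in Hilbert space), Burkholder, Freedman and McDiarmid, we use the following facts. In (F1)--(F3), $X$ is an iid matrix with a fixed atom.
\begin{itemize}
\item[(F1)] \cite[Theorem 2.1]{TVcirc} For all $A,C$ there is $C'$ such that $\PP(\sigma_1(X+D)\le n^{-C'})\lesssim n^{-A}$ for every deterministic $D$ with $\|D\|\le n^C$. In particular, all our factors are invertible w.o.p.
\item[(F2)] \cite[Corollary 6.3]{TVsm} There is $c>0$ such that $\PP(|\sqrt n(Xv)_1-z|<c)\le1-c$ for all unit vectors $v$ and all $z$.
\item[(F3)] \cite[Theorem 1.1]{RebV}, applied to real and imaginary parts. For small fixed $a>0$, w.o.p. one can delete at most $2an$ rows of $X$ and leave a matrix of norm at most $C/a$.
\item[(F4)] \cite{CW} A nonzero polynomial $F$ of degree $d$ in Gaussian variables satisfies $\PP(|F|\le e^{-dy}\|F\|_2)\le Cde^{-y}$.
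\item[(F5)] \cite{Ess} For independent real variables $\zeta_j$ with symmetrizations $\tilde\zeta_j$, the probability that $\sum\zeta_j$ lies in a given interval of length $a$ is at most $Ca(\sum\E\tilde\zeta_j^2\mathbf 1_{\{|\tilde\zeta_j|\le a\}})^{-1/2}$.
\item[(F6)] If a matrix has independent entries of second moment at most $1/n$, then for fixed $a>0$, w.o.p. at most $an$ singular values exceed $\sqrt{2/a}$. Indeed, their expected number is at most $an/2$, and changing a row changes it by at most one.
\item[(F7)] If $G$ is standard Gaussian and $D$ is any complex matrix, then $\PP(\sigma_1(D+G)\le a)\lesssim n^{3/2}a$. Indeed, on this event some row is within $a\sqrt n$ of the span of the others.
\end{itemize}

\section{A Local Law for Arbitrary Deformations}\label{secll}

The eigenvalues of $XT$ are the zeros of $\det(X-zT^{-1})$. The norm of $zT^{-1}$ may be exponentially large in $M$, so we need estimates which do not involve it.

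\subsection{A Preliminary Lemma}
The following construction stops Eldan's stochastic localization \cite{Eld} at prescribed values of the variance.

\begin{lemma}\label{mart}
Let $\zeta$ be a bounded centered complex variable of variance $V$, and let $J\ge1$. There is a martingale $0=\zeta_0,\dots,\zeta_J=\zeta$ whose increments all have conditional variance exactly $V/J$.
\end{lemma}

\begin{proof}
Let $\mathcal F_t$ be the filtration of $t\zeta+\beta_t$, where $\beta$ is an independent planar Brownian motion. By Bayes' formula, $\operatorname{Var}(\zeta|\mathcal F_t)$ is continuous. It starts at $V$ and tends to $0$. Let $t_l$ be its hitting time of $V(1-l/J)$, with $t_J=\infty$, and put $\zeta_l=\E(\zeta|\mathcal F_{t_l})$. The claim is the law of total variance.
\end{proof}

\subsection{Bounded Entries}

\begin{lemma}\label{ll}
Let $W$ have independent centered entries bounded by $2n^{-1/4}$. Suppose that they have variance $\varsigma/n$, with $\varsigma\in[1/2,1]$, apart from at most $n^{3/4}$ entries in each row and column which vanish. Let $A$ be deterministic, and suppose that $\varsigma H_A(\omega_A^2)=1$ for some $\omega_A\ge c$. Put $\eta_*=n^{-1}\log^{10}n$ and $m_x=|R(A,\omega_A)x|$. For $\eta_*\le\eta\le1$ and deterministic $x,y$, w.o.p.
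\[
|R(A+W,\eta)_{xy}-R(A,\omega_A)_{xy}|\lesssim(\eta+\delta)m_xm_y,\qquad\delta=\bigl((n\eta)^{-1/2}+n^{-1/5}\bigr)\log^2n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: The flow.} Apply Lemma \ref{mart} independently to the entries, with $J=n^{100}$. We get a martingale $A=Y_0,\dots,Y_J=A+W$. Put $h=\varsigma/J$, and for $\omega\in[c/2,3]$ define
\[
\eta_0=\omega,\qquad\eta_{l+1}=\eta_l-h\,s(Y_l,\eta_l),\qquad R=R(Y_l,\eta_l).
\]
Let $x,y$ now range over the two given vectors and the coordinate vectors. Stop when $\eta_l\le\eta$, or when $|R_{xy}-R(A,\omega)_{xy}|>c_1m_xm_y$ for some pair, where $c_1$ is a small constant. We have $\operatorname{Im}R(A,\omega)_{xx}\asymp m_x^2$, and $s(A,\omega)\asymp1$ by \eqref{H}. Hence, before stopping,
\begin{equation}\label{boot}
s(Y_l,\eta_l)\asymp1,\qquad|Rx|^2\lesssim m_x^2/\eta_l,\qquad\max_a(|R_{xa}|+|R_{ax}|)\lesssim m_x .
\end{equation}

\emph{Step 2: One increment.} Let $\Delta$ be the Hermitization of $Y_{l+1}-Y_l$, let $|\Delta|_1=\sum|\Delta_{ab}|$, and let $R'=R(Y_{l+1},\eta_l)$. Expectations in this step are conditional on the past, and we omit the factor $m_xm_y$ from all bounds. We have
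\[
R'-R=-R\Delta R+R\Delta R'\Delta R=-R\Delta R+R\Delta R\Delta R-R\Delta R\Delta R'\Delta R .
\]
The entries of $\Delta$ are at most $4n^{-1/4}$, and $\E|\Delta|_1\le2n^2\sqrt h$. So $|\Delta|_1\le n^{-1/5}$ except with probability $O(e^{-cn^{1/20}})$. The exception is negligible, since the $(x,y)$ entry of each term is $n^{O(1)}$. Outside it, the entries of $R'$ are bounded.

The linear term has mean zero. In the quadratic term, the variances $\E|\Delta_{ab}|^2$ contribute $\ii hs(R^2)_{xy}$, with an error $O(hn^{-1/4}/\eta_l)$ from the vanishing entries. By Cauchy--Schwarz, the moments $\E\Delta_{ab}^2$ contribute
\[
O\Bigl(\frac hn\frac{\|R\|_{\HS}}{\eta_l}\Bigr)=O\Bigl(\frac h{\eta_l}(n\eta_l)^{-1/2}\Bigr).
\]
The cubic term is at most $C|\Delta|_1(\sum|R_{xa}||\Delta_{ab}|)(\sum|\Delta_{ab}||R_{by}|)$. Monomials containing two independent entries have mean $O(h^{3/2})$ and are negligible. By \eqref{boot}, the others contribute $O(hn^{-1/4}/\eta_l)$.

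Since $\partial_\eta R=\ii R^2$, passing from $\eta_l$ to $\eta_{l+1}$ adds $-\ii hs(R^2)_{xy}$, up to a mean error $O(n^{10}h^{3/2})$. This cancels the main term. The increment of $R_{xy}$ therefore has mean
\[
O\bigl(h\eta_l^{-1}(n^{-1/4}+(n\eta_l)^{-1/2})\bigr).
\]
In the same way, the first expansion shows that the increment is $O(n^{-1/5})$ and has variance $O(h/(n\eta_l^2)+hn^{-1/2}/\eta_l)$. Sum these bounds using $h\asymp\eta_l-\eta_{l+1}$, and apply Freedman's inequality. We find that w.o.p.
\begin{equation}\label{flow}
|R(Y_l,\eta_l)_{xy}-R(A,\omega)_{xy}|\lesssim\delta\,m_xm_y
\end{equation}
up to the stopping time. In particular, the second stopping rule is never used.

\emph{Step 3: The choice of $\omega$.} Take a union bound over a grid of mesh $n^{-3}$. By \eqref{flow}, a trajectory which is not stopped ends at $\chi(\omega)+O(\delta)$, where $\chi(\omega)=\omega(1-\varsigma H_A(\omega^2))$. By \eqref{H}, $\chi(\omega)/(\omega-\omega_A)\gtrsim1$. So the trajectory from $c/2$ is stopped, while that from $3$ is not.

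Choose neighboring grid points of which only the lower is stopped. We have $|\partial_\eta s|\le s/\eta$, and $s/\eta$ decreases in $\eta$. The two trajectories therefore stay ordered, and in one step their distance grows at most by the factor $\eta_l/\eta_{l+1}$ of the lower one. Hence the upper one ends in $[\eta,\eta+O(n^{-2})]$, and it starts at $\omega=\omega_A+O(\eta+\delta)$. The claim follows from \eqref{flow} and the resolvent identity.
\end{proof}

\subsection{Large Entries and the Least Singular Value}
Let $X$ be admissible. Let $S$ be its conditional expectation given the positions and values of the entries exceeding $n^{-1/4}$ in modulus, and write
\begin{equation}\label{split}
X=S+W .
\end{equation}
The entries of $S$ are iid and centered, with $\E|S_{ij}|^2\lesssim\epsilon^2/n$. An entry is large with probability at most $n^{-1/2}$. So w.o.p. the conditional law of $W$ satisfies the hypotheses of Lemma \ref{ll}, with $\varsigma=1-O(\epsilon^2)$.

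\begin{lemma}\label{cons}
Let $X$ be admissible, let $A$ be deterministic with $H_A(u_0)=1$ for some $u_0\ge c$, and put $Y=X+A$. Then w.o.p. $\omega_{S+A}^2=u_0+O(\epsilon)$ and
\begin{equation}\label{entries}
s(Y,\eta)\asymp1\quad(\eta_*\le\eta\le1),\qquad\max_{a,b}|R(Y,\eta)_{ab}|\lesssim1+\eta_*/\eta\quad(\eta>0).
\end{equation}
The bounds \eqref{entries} persist if $X$ is multiplied by $1-o(1)$, or if one entry is replaced by an arbitrary constant. If the atom of $X$ converges in law to a nonconstant variable, then
\begin{equation}\label{wegner}
\PP(\sigma_1(Y)\le a/n)\lesssim(a+n^{-1/4})\log^{10}n\qquad(0<a<1).
\end{equation}
\end{lemma}

\begin{proof}
For $u\asymp1$ we have $\E|H_{S+A}(u)-H_A(u)|\lesssim n^{-1/2}\E\|S\|_{\HS}\lesssim\epsilon$. A change of rank one alters $H$ by $O(1/n)$. McDiarmid's inequality and \eqref{H} now locate $\omega_{S+A}$, and show that it is bounded below in the two variants as well. Lemma \ref{ll} gives \eqref{entries} for $\eta\ge\eta_*$. For smaller $\eta$, use that $\eta\operatorname{Im}R_{aa}$ increases with $\eta$ and that $|\partial_\eta R_{ab}|\le\max_a\operatorname{Im}R_{aa}/\eta$.

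For \eqref{wegner} we use distances, as in \cite{RudV}. If $y$ is a unit vector, then
\[
|y_b|\le|R^*e_b|\,|R^{-1}y|\lesssim\eta^{-1/2}|R^{-1}y|\qquad(\eta\ge\eta_*).
\]
Suppose that $\sigma_1(Y)\le a/n$. The corresponding left singular vector then has coordinates $O(\sqrt{\eta_*})$, so $\gtrsim1/\eta_*$ of them exceed $1/(2\sqrt n)$. Let $\nu^{i}$ be a unit vector annihilated by all rows but the $i$-th, and depending only on those rows. For each of the above coordinates $i$ we have $|Y\nu^i|\le2a/\sqrt n$. Taking $\eta=n^{-1/2}$ shows that the coordinates of $\nu^i$ are $O(n^{-1/4})$.

For a given $i$, these two properties of $\nu^i$ hold together with probability $O(a+n^{-1/4})$. This follows from (F5), applied to the real or the imaginary part of $\sqrt n(Y\nu^i)_i$. Markov's inequality for the number of such $i$ finishes the proof.
\end{proof}

\section{Singular Values of Long Products}\label{secsing}

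\subsection{Preliminary Definitions and Lemmas}
Let $T$ be invertible and $B=T^{-1}$. For real $x$ put
\[
w_T(x)=\sum_i\frac{a_i}{1+a_i^2},\qquad a_i=\frac{e^{x/2}}{\sigma_i(T)} .
\]
The function $\log w_T$ is Lipschitz. Let $e_k(T)$ be the $k$-th elementary symmetric function of the $\sigma_i(T)^2$.

\begin{lemma}\label{quant}
The function $r_T$ is strictly decreasing. Its inverse $\kappa=\kappa_T$ satisfies $H_{zB}(\kappa(x)/n)=1$ for $x=\log|z|^2$.
\begin{enumerate}
\item On an interval $J$ where $\kappa\ge cn$, we have $|\kappa''|\lesssim|\kappa'|\lesssim w_T$ and
\begin{equation}\label{wbound}
w_T(x)\lesssim\int_Je^{-|x-y|/2}|\kappa'(y)|\,dy+ne^{-\dist(x,J^c)/2}.
\end{equation}
\item A perturbation of $T$ of rank $\ell=o(n)$ changes $\kappa$ and $w_T$ on $J$ by $O(\ell)$.
\item For integers $0<k<n$, we have $\log(e_k(T)k!/n^k)=\Psi_T(k)+O(\log n)$, where $\Psi_T$ is a primitive of $r_T$.
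\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=\mathfrak n_T^{-1}(k)$, $p_i=\sigma_i^2/(\sigma_i^2+e^y)$ and $b=-\mathfrak n_T'(y)=\sum p_i(1-p_i)$. Then $b\le k(1-k/n)$ and $-r_T'=1/b-1/k$, so
\[
\frac k{nb}\le-r_T'(k)\le\frac1b .
\]
Also $|\mathfrak n_T''|\le b$, which gives $|r_T''|\le2/b^2$. The identity for $H_{zB}$ restates \eqref{defr}.

When $k=\kappa(x)\ge cn$, we have $|\kappa'(x)|\asymp b$ and $y=x+O(1)$. So $b\lesssim w_T(x)$, and $O(b)$ of the numbers $\log\sigma_i^2$ lie within distance $1$ of $x$. Since $w_T(x)\le\sum e^{-|x-\log\sigma_i^2|/2}$, part (1) follows. Part (2) follows from interlacing and \eqref{H}.

A sum of independent Bernoulli variables with integer mean $k$ has $k$ as a mode \cite{Dar}. With the parameters $p_i$, this gives
\[
(n+1)^{-1}\le e_k(T)e^{-ky}/\det(1+e^{-y}T^*T)\le1 .
\]
The derivative in $k$ of $ky+\log\det(1+e^{-y}T^*T)$ is $y$. Part (3) now follows from Stirling's formula.
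\end{proof}

\subsection{One Random Factor}
With $S$ and $\varsigma$ as in \eqref{split}, define
\[
U(z)=\max_{u\ge0}\bigl(\Phi(zB,\sqrt u)-nu\bigr),\qquad U_S(z)=\max_{u\ge0}\bigl(\Phi(S-zB,\sqrt u)-nu/\varsigma\bigr).
\]
In the bulk the maxima are attained at $\kappa/n$ and $\omega_{S-zB}^2$, and
\begin{equation}\label{U}
z\partial U=n-\kappa(\log|z|^2),\qquad\partial\bar\partial U=|z|^{-2}|\kappa'(\log|z|^2)| .
\end{equation}
For $\gamma\in[g,n]$ put $\delta_\gamma=\epsilon+\gamma^{-1/6}$. The point of the next lemma is that its errors scale with $w_T$, which may be far smaller than $n$.

\begin{lemma}\label{pot}
Let $T$ be deterministic and $X$ admissible. Suppose that $\kappa_T(x)\ge cn$, and put $\Gamma=\gamma+w_T(x)$ and $\eta=\sqrt\gamma/n$. There is $c'>0$ such that w.o.p., on the annulus $|\log|z|^2-x|\le c'$, we have $s(X-zB,\eta)\lesssim1$ and
\[
\osc\bigl(\Phi(X-zB,\eta)-U_S(z)\bigr)\lesssim\gamma^{-1/6}\Gamma,\qquad\osc(U_S-U)\lesssim\delta_\gamma\Gamma .
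\]
Here $\osc$ denotes the supremum minus the infimum.
\end{lemma}

\begin{proof}
Since $|\kappa'|\lesssim n$, we have $\kappa\ge cn/2$ on the annulus. To get failure probability $O(n^{-A})$ we may assume $\|X\|_{\HS}\le n^{A+1}$. Writing $zB=X-(X-zB)$ shows that the resolvents below are $n^{O(1)}$-Lipschitz in $\log z$, as are the derivatives $z\partial\Phi$. So it suffices to prove the estimates on derivatives for each fixed $z$. The bound on $s$ is in Lemma \ref{cons}.

\emph{Step 1: Removing a few entries.} Write $B=\sum\sigma_i^{-1}u_iv_i^*$. Put $w_i=a_i/(1+a_i^2)$, $Q=\sum w_iu_iu_i^*$ and $Q'=\sum w_iv_iv_i^*$. Obtain $S^\circ$ from $S$ by erasing the entries with
\[
|S_{ab}|^2(Q_{aa}+Q'_{bb})>\sqrt\gamma .
\]
By the inequalities of Markov and Bernstein, there are w.o.p. $O(\Gamma/\sqrt\gamma)$ of these. Also $|\E S^\circ_{ab}|\lesssim\epsilon^2n^{-1}(Q_{aa}+Q'_{bb})^{1/2}$, so $\|\E S^\circ\|_{\HS}\lesssim1$. Each of $Q^{1/2}S^\circ$ and $S^\circ Q'^{1/2}$ is a sum of independent matrices of Hilbert--Schmidt norm at most $\gamma^{1/4}$, with total variance $O(\epsilon^2\Gamma)$. Hence, w.o.p.,
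\begin{equation}\label{di}
\sum_iw_id_i^2\lesssim\epsilon^2\Gamma+\sqrt\gamma\log^4n\lesssim\delta_\gamma^2\Gamma,\qquad d_i=|S^\circ v_i|+|S^{\circ*}u_i| .
\end{equation}

If $\|X'\|\le n^C$ and $n^{-1}\le\eta'\le1$, then $(X'-zB)(X'-zB)^*+\eta'^2$ lies between $n^{-C'}$ and $n^{C'}$ times $1+|z|^2BB^*$. By interlacing, replacing $S$ by $S^\circ$ therefore changes $\Phi(X-zB,\eta)$ and $U_S$ by $O(\Gamma\gamma^{-1/2}\log n)$. So we may make this replacement.

\emph{Step 2: Derivatives.} Let $\omega=\omega_{S^\circ-zB}$. By Lemma \ref{cons} and the bound on the rank of $S-S^\circ$, we have $\omega^2=\kappa/n+O(\delta_\gamma)$. Put $R^\circ=R(S^\circ-zB,\omega)$ and $R^0=R(-zB,\omega)$, and let $x_i=(0,v_i)$ and $y_i=(u_i,0)$.

The plane spanned by $x_i,y_i$ is invariant under $R^0$, which has norm $O(b_i)$ on it, where $b_i=(1+a_i^2)^{-1/2}$. Applying the resolvent identity once and twice gives
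\[
|R^\circ x_i|+|R^\circ y_i|\lesssim b_i(1+d_i),\qquad|(R^\circ-R^0)_{x_iy_i}|\lesssim b_i^2(d_i+d_i^2).
\]
Now
\[
z\partial\Phi(S^\circ+W-zB,\eta)=-\sum_i\frac z{\sigma_i}R(S^\circ+W-zB,\eta)_{x_iy_i},
\]
and $z\partial U_{S^\circ}$ is the same sum with $R^\circ$. By Lemma \ref{ll} and \eqref{di}, their difference is $O(\gamma^{-1/6}\sum w_i(1+d_i)^2)=O(\gamma^{-1/6}\Gamma)$.

Replacing $R^\circ$ by $R^0$ costs $O(\sum w_i(d_i+d_i^2))=O(\delta_\gamma\Gamma)$. Replacing $\omega^2$ by $\kappa/n$ also costs $O(\delta_\gamma\Gamma)$, and turns the sum into $z\partial U$. It remains to integrate in $z$.
\end{proof}

The bound \eqref{wegner} is too weak for a union bound over $M$ factors. We avoid it by a perturbation of low rank, which is harmless by Lemma \ref{quant}(2). Let $\Delta=G_1G_2^*$, where $G_1,G_2$ are independent complex standard Gaussian matrices of size $n\times\ell$, with $\ell=\lceil\gamma^{2/3}\rceil$.

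\begin{corollary}\label{count}
In the setting of Lemma \ref{pot}, let $N(x)$ be the number of eigenvalues of $(X+\Delta)T$ with $|\lambda|^2>e^x$. Then w.o.p. $|N(x)-\kappa_T(x)|\lesssim\delta_\gamma^{1/2}\Gamma$.
\end{corollary}

\begin{proof}
Fix $Y=X-zB$ with $s(Y,\eta)\lesssim1$. In the singular bases of $Y$, expand $\det(Y+\Delta)$ in the principal minors of $\Delta$. These are orthogonal, so
\[
\E_\Delta|\det(Y+\Delta)|^2=\sum_{j\le\ell}\binom\ell j(j!)^2e_{n-j}(Y).
\]
This is at most $(\ell/\eta)^{2\ell}e^{\Phi(Y,\eta)}$. At most $2n\eta s\le\ell$ singular values of $Y$ are below $\eta$, so it is at least $\prod_{\sigma_i>\eta}\sigma_i^2\ge e^{\Phi(Y,\eta)-\ell}$.

By (F4) and Markov's inequality, $\log|\det(Y+\Delta)|^2-\Phi(Y,\eta)$ thus has exponential tails on the scale $\ell\log n$. Its average over a circle is therefore $O(\ell\log^2n)$ w.o.p.

Let $F(x)$ be the average of $\log|\det(Y+\Delta)|^2$ over $|z|^2=e^x$. By Jensen's formula, $F$ is convex with right derivative $n-N(x)$. By Lemma \ref{pot}, its increments agree with those of $U$ up to $O(\delta_\gamma\Gamma)$. Take difference quotients with steps $\pm\delta_\gamma^{1/2}$, and use \eqref{U} and $|\kappa'|\lesssim\Gamma$.
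\end{proof}

\subsection{Proof of Theorem \ref{sing}}
Choose nested intervals $[\tau/2,1-\tau/2]=I_0\supset I_1\supset\cdots\supset[\tau,1-\tau]$, with margins of order $j^{-2}$ between $I_{j-1}$ and $I_j$. We claim that a product $T$ of $m-1$ of the factors, with $m\le\min(2^j,M)$, satisfies w.o.p.
\begin{equation}\label{ind}
\Bigl|\frac{r_T(k)}m-\log\Bigl(1-\frac kn\Bigr)\Bigr|\le\varepsilon_j,\qquad\Bigl|1+\frac{n-k}m\,r_T'(k)\Bigr|\le\varepsilon_j\qquad(k/n\in I_j),
\end{equation}
where $\varepsilon_j=Cj\delta_g^{1/4}$. By \eqref{eps}, this implies the theorem. The induction involves fewer than $M$ splittings, so the union bound is harmless.

For $m=1$ we have $T=I$ and $r_T(k)=\log(1-k/n)$. For $2^{j-1}<m\le2^j$, write $T=T_1XT_2$, where $T_i$ has $m_i-1$ factors, $m_1+m_2=m$ and $m_i\le2^{j-1}$. Condition on $T_1,T_2$ satisfying \eqref{ind} at level $j-1$. Then $\bar r=r_{T_1}+r_{T_2}$ satisfies \eqref{ind} on $I_{j-1}$, with error $\varepsilon_{j-1}$.

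Put $\gamma=n/m$, $\bar\kappa=\bar r^{-1}$ and $J=\bar r(nI_{j-1})$. On $J$ we have $|\bar\kappa'|\asymp\gamma$. Since $|r_{T_i}''|\lesssim|r_{T_i}'|^2$, we also have $|\bar\kappa''|\lesssim\gamma$. We shall shrink $J$ a bounded number of times, each time by a small multiple of $m/j^2$ at both ends. After such a step the last term of \eqref{wbound} is $ne^{-cm/j^2}\lesssim\gamma$.

\emph{Step 1: A Gaussian factor.} Let $G$ be an independent iid matrix with complex Gaussian atom, and put $T'=T_2GT_1$. By unitary invariance and Cauchy--Binet,
\[
\frac{e_k(T')}{e_k(T_1)e_k(T_2)\,k!/n^k}
\]
is a convex combination of normalized squared $k\times k$ minors of a Gaussian matrix. Each has the law of $\prod_{i\le k}(\chi_i/i)$, where the $\chi_i$ are independent Gamma variables of shape $i$. This product has mean one, and its moment of order $-1/2$ is $n^{O(1)}$. By convexity the same holds for the ratio, so its logarithm is $O(\log^2n)$ w.o.p.

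Lemma \ref{quant}(3) now gives $\Psi_{T'}=\Psi_{T_1}+\Psi_{T_2}+O(\log^2n)$ at the integers. Since $\Psi_{T'}$ is concave, difference quotients with step $\sqrt\gamma\log n$ give $r_{T'}=\bar r+O(\gamma^{-1/2}\log n)$. After shrinking $J$ and using Lemma \ref{quant}(1), we obtain
\begin{equation}\label{gj}
\kappa_{T'}=\bar\kappa+O(\sqrt\gamma\log n),\qquad|\kappa_{T'}'|\lesssim\gamma,\qquad w_{T'}\lesssim\gamma\qquad\text{on }J .
\end{equation}

\emph{Step 2: Counting eigenvalues in two ways.} Let $\Delta,\Delta'$ be independent perturbations as in Corollary \ref{count}. The matrices
\[
(X+\Delta)\cdot T_2(G+\Delta')T_1\qquad\text{and}\qquad(G+\Delta')\cdot T_1(X+\Delta)T_2
\]
have the same eigenvalues, and hence the same counting function $N$. Apply Corollary \ref{count} and Lemma \ref{quant}(2) to the first, on a grid of mesh $1/n$. By \eqref{gj},
\[
N=\bar\kappa+O(\delta_\gamma^{1/2}\gamma)\ge\tau n/3\qquad\text{on }J .
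\]
Now apply them to the second. At the point $x_*$ where $\kappa_T(x_*)=\tau n/5$, we get $N(x_*)\le\tau n/4$. So $J$ lies to the left of $x_*$, and the corollary applies throughout $J$. It gives
\begin{equation}\label{cmp}
|\kappa_T-\bar\kappa|\lesssim\delta_\gamma^{1/2}(\gamma+w_T)\qquad\text{on }J .
\end{equation}

\emph{Step 3: Differentiation.} Since $|\kappa_T''|\lesssim|\kappa_T'|$, \eqref{cmp} implies $|\kappa_T'|\lesssim\gamma+\delta_\gamma^{1/2}w_T$. Let
\[
\Theta=\sup_{x\in J}\frac{w_T(x)}{\gamma+ne^{-\dist(x,J^c)/4}} .
\]
Then \eqref{wbound} gives $\Theta\lesssim1+\delta_\gamma^{1/2}\Theta$, so $\Theta\lesssim1$. Shrink $J$ again. Now $w_T\lesssim\gamma$, so $\kappa_T-\bar\kappa=O(\delta_\gamma^{1/2}\gamma)$, and both functions have second derivative $O(\gamma)$. Hence $\kappa_T'-\bar\kappa'=O(\delta_\gamma^{1/4}\gamma)$. For the inverse functions this reads
\[
r_T=\bar r+O(\delta_\gamma^{1/2}),\qquad r_T'=\bigl(1+O(\delta_\gamma^{1/4})\bigr)\bar r'\qquad\text{on }nI_j .
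\]
The constants do not depend on $j$, because $\varepsilon_{j-1}\le1/2$. As $\delta_\gamma\le\delta_g$, this proves \eqref{ind}. \qed

\subsection{The Mesoscopic Density}
From now on
\[
T=z_0^{-1}X_2\cdots X_M,\qquad B=T^{-1},
\]
so that the point of interest is $z=1$. Theorem \ref{sing}, with $\tau/2$ in place of $\tau$, and \eqref{wbound} give w.o.p.
\begin{equation}\label{good}
\kappa_T(0)\ge\tau n/2,\qquad|\kappa_T'(0)|=(1+o(1))\rho,\qquad w_T(0)\lesssim g\asymp\rho .
\end{equation}
Both $B$ and a heavy-tailed factor have very large singular values. The next lemma says that they do not cancel.

\begin{lemma}\label{trans}
Let $X'$ be independent of $T$ and satisfy the hypothesis of {\rm(F6)}. Then w.o.p., for all $|z|\ge1/2$ and all vectors $x$,
\[
|Bx|\lesssim|x|+|(X'-zB)x|,\qquad|B^*x|\lesssim|x|+|(X'-zB)^*x| .
\]
\end{lemma}

\begin{proof}
The case $M=1$ is trivial, and by symmetry we need only prove the first bound. Fix a small $a>0$. By (F6) there is a subspace $E$, determined by $X'$ and of dimension at most $an$, with $\dist(X'x,E)\lesssim|x|$ for all $x$. Taking $v=Bx$, we see that it suffices to prove
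\begin{equation}\label{tr}
|v|\lesssim|Tv|+\dist(v,E)\qquad\text{for all }v .
\end{equation}
Write $T=T'X_M$. By \eqref{good}, $T$ has $\gtrsim n$ singular values $\gtrsim1$. By (F6), so does $T'$. Condition on $T'$, and let $V$ be the span of the corresponding right singular vectors. For $|I|\le2an$, let $\Pi_I$ be the projection onto the vectors of $V$ which vanish on $I$. Its rank is at least $c_1n$, with $c_1$ independent of $a$.

We can greedily select $c_1n/2$ coordinate vectors whose images under $\Pi_I$ are each at distance at least $\sqrt{c_1/2}$ from the span of the preceding ones. For a fixed unit vector $v$, expose the other coordinates of $X_Mv$, and then the selected ones in reverse order. Each step determines one Gram--Schmidt coefficient of $\Pi_IX_Mv$. By (F2), it exceeds $c/\sqrt n$ with conditional probability at least $c$. So $|\Pi_IX_Mv|\ge c_2$ except with probability $e^{-c_2n}$, where $c_2$ is independent of $a$.

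For small $a$, we may take a union bound over $I$ and over a net of mesh $ca$ in the unit sphere of $E$. For the set $I$ given by (F3), the matrix $\Pi_IX_M$ then has norm at most $C/a$ and is bounded below on $E$. Since $|Tv|\gtrsim|\Pi_IX_Mv|$, \eqref{tr} follows.
\end{proof}

\begin{lemma}\label{dens}
Let $X$ be admissible and independent of $T$, and let $r\to0$. Then w.o.p. $\partial\bar\partial U_S=(1+o(1))\rho$ on $|z-1|\le r$.
\end{lemma}

\begin{proof}
Let $u_0=\omega_{S-B}^2\asymp1$. By Lemma \ref{trans}, $((S-B)(S-B)^*+u_0)^{-1/2}B$ is bounded. So
\[
\log\det\bigl((S-zB)(S^*-\tilde zB^*)+u\bigr)-\Phi(S-B,\sqrt{u_0})
\]
is holomorphic and $O(n)$ on a polydisc of fixed size about $(z,\tilde z,u)=(1,1,u_0)$. By \eqref{H}, its second derivative in $u$ at the center is at most $-cn$. By the implicit function theorem, $U_S-U_S(1)$ extends holomorphically in $(z,\bar z)$ to a fixed polydisc, with the bound $O(n)$. The same holds for $U-U(1)$.

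By Lemma \ref{pot}, the difference of these two functions is $O(\delta_gg)$ on a fixed disc about $1$. On a smaller disc it agrees with its Taylor polynomial of degree $d=O(\log(M/\delta_g))$ up to $O(\delta_gg)$, together with two derivatives. By the Markov brothers' inequality its second derivatives are $O(d^4\delta_gg)$. This is $o(g)$ by \eqref{eps}. Conclude with \eqref{U} and \eqref{good}.
\end{proof}

\section{A Factor with a Gaussian Component}\label{secg}

Let $\F=\C$ in case (1) of Theorem \ref{main}, and $\F=\R$ in case (2). Put
\[
L=g^{1/2000},\qquad t=1/L,\qquad\theta=L^{-1/2},\qquad r=L^{-100},\qquad\mathcal D=\{|z-1|\le r\}.
\]

\begin{theorem}\label{gd}
Let $\tilde X=X_0+\sqrt{t/n}\,G$, where $X_0,G,T$ are independent, $G$ is standard Gaussian over $\F$, and $X_0$ has entries in $\F$. Suppose that $\tilde X$ and $X_0/\sqrt{1-t}$ are admissible. Then the zeros of $w\mapsto\det(\tilde X-(1+w/\sqrt\rho)B)$ converge in distribution to a process which depends only on $\F$. Their number in any fixed disc has bounded moments of all orders.
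\end{theorem}

\subsection{Overview and Preliminaries}
We impose the rows of $Y(z)=\tilde X-zB$ one at a time, keeping to the end rows which are almost purely Gaussian. When $k$ rows remain, the kernel is a $k$-dimensional space depending on $z$. We show that the distance between the kernels at two nearby points hardly changes as $k$ decreases. This determines the distribution of the zeros.

We need two facts about shifted Gaussian matrices. The sampling step in the first is borrowed from \cite{TVsv}.

\begin{lemma}\label{rect}
Let $A$ be deterministic and $G$ standard Gaussian, both of size $m\times(m+q)$ over $\F$. Then $\|(A+G)^+\|\le C\sqrt{m+q}/q$, except with probability $Ce^{-cq}$.
\end{lemma}

\begin{proof}
First let $m\le q$, and let $\beta=\dim_\R\F$. We may assume $\|G\|\le C\sqrt q$. For small $a$, a unit vector $u$ with $|u^*(A+G)|\le a\sqrt q$ lies in the symmetric convex body
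\[
\mathcal E=\{u:|u|\le1,\ |u^*A|\le2C\sqrt q\}.
\]
Cover $\mathcal E$ by $(3/a)^{\beta m}$ translates of $a\mathcal E$. Some center $u_0$ then has $|u_0|\ge1/2$ and $|u_0^*(A+G)|\lesssim a\sqrt q$. For a given center this has probability at most $(C'a)^{\beta(m+q)}$. The union bound proves the claim.

For $m>q$, take a uniformly random $q$-dimensional subspace $E\subset\F^m$. The rows in $E^\perp$ have a kernel of dimension $2q$. On that kernel, the rows in $E$ form a shifted Gaussian matrix whose pseudoinverse is $(A+G)^+|_E$. So $\|(A+G)^+|_E\|\lesssim q^{-1/2}$. On the other hand, $\|(A+G)^+|_E\|\gtrsim\sqrt{q/m}\,\|(A+G)^+\|$ except with probability $Ce^{-cq}$.
\end{proof}

\begin{lemma}\label{shrink}
Let $P_K$ be a projection of rank $K\ge2/\theta$ in $\C^n$. Let $A$ be a complex $K\times n$ matrix with $\|A\|\le\theta^2\sqrt K$, and let $G$ be standard Gaussian over $\F$. Let $P_k$ project onto the vectors in the range of $P_K$ which are annihilated by rows $k+1,\dots,K$ of $A+G$. Let $A_k$ consist of the first $k$ rows of $A$. Then w.o.p. $\|A_kP_k\|\le\theta\sqrt k$ for all $k$. If $k\ge1/\theta$ and $W$ is a deterministic matrix with $k$ rows, then w.o.p. $\|WP_k\|\lesssim\sqrt{k/K}\,\|W\|$.
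\end{lemma}

\begin{proof}
Let $j$ decrease from $K$, and stop if $\|A_jP_j\|>\theta\sqrt j$. We have $P_{j-1}=P_j-xx^*/|x|^2$, where $x=P_j\zeta+b$, the vector $\zeta$ is standard Gaussian, and $|b|\le\theta\sqrt j$. Thus $|x|^2\le j(1+C\theta+Cj^{-1/3})$ except with probability $Ce^{-cj^{1/3}}$.

Fix a vector $a$, and put $\alpha_j=|P_ja|^2$. Then $\alpha_{j-1}/\alpha_j=1-|\zeta'+b'|^2/|x|^2$, where $\zeta'$ is a centered Gaussian scalar of variance one and $b'$ is known. By Anderson's inequality, $\E e^{-y|\zeta'+b'|^2}\le1-y+2y^2$. So, for $j>k$ and conditionally on the past,
\[
\E(\alpha_{j-1}/\alpha_j)^k\le\exp\Bigl(-\frac kj\bigl(1-C\theta-Cj^{-1/3}-Ck/j\bigr)\Bigr).
\]
Since $\theta\log n\to0$, the mean of $\alpha_k^k$ on the event that level $k$ is reached is at most $(C|a|^2k/K)^k$.

Apply Markov's inequality to $a=W^*u$, with $u$ in a $\frac12$-net of the unit sphere of $\C^k$. This shows that, except with probability $e^{-k}$, either we stop earlier or $\|WP_k\|\lesssim\sqrt{k/K}\|W\|$. Taking $W=A_k$ shows that w.o.p. we do not stop at any level $k\ge k_*=\lceil1/\theta\rceil$. For $k<k_*$ we have $\|A_kP_k\|\le\|A_{k_*}P_{k_*}\|\lesssim\theta^{3/2}$.
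\end{proof}

\subsection{The Choice of Rows}
We identify a subspace of $\F^n$ with an isometry onto it. Let $Y_0(z)=X_0-zB$. Let $\mathcal U''\supset\mathcal U'$ be spanned by the left singular vectors of $Y_0(1)$ with singular values at most $L^{-4}$ and $L^{-16}$ respectively. The bound $s\asymp1$ in \eqref{entries}, used on dyadic scales, shows that w.o.p. their dimensions satisfy $K''\asymp L^{-4}n$ and $K'\asymp L^{-16}n$. Put $K=\lfloor L^{-26}n\rfloor$.

Reveal the rows of $G$ orthogonal to $\mathcal U''$, and let $P''$ project onto the kernel of the corresponding rows of $Y(1)$. Then w.o.p. $\|Y_0(1)P''\|\lesssim1$. By Lemma \ref{trans}, both $\mathcal U''^*(1+BB^*)^{1/2}$ and $(1+B^*B)^{1/2}P''$ are bounded. Hence
\[
\|\mathcal U''^*BP''\|_{\HS}^2\lesssim\|B(1+B^*B)^{-1}\|_{\HS}^2\le w_T(0)\lesssim g .
\]
So we can choose a $K$-dimensional subspace $\mathcal U\subset\mathcal U'$ with $\|\mathcal U^*BP''\|^2\lesssim g/K'$.

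Now reveal the rows of $G$ in $\mathcal U''\ominus\mathcal U$, and let $\mathcal F$ be generated by $X_0$, $T$ and all revealed rows. Choose a uniformly random flag $\mathcal U=\mathcal U_K\supset\mathcal U_{K-1}\supset\cdots$ over $\F$. Let $Y_k(z)$ and $B_k$ consist of the rows orthogonal to $\mathcal U_k$, and let $P_k(z)$ project onto $\ker Y_k(z)$. Define
\begin{equation}\label{D}
D_k(z,z')=\tfrac12\|P_k(z)-P_k(z')\|_{\HS}^2=|z-z'|^2\,\|Y_k(z')^+B_kP_k(z)\|_{\HS}^2 .
\end{equation}
The two expressions agree because both equal $\|(1-P_k(z'))P_k(z)\|_{\HS}^2$. Put
\[
\hat\rho=\|Y_K(1)^+B_KP_K(1)\|_{\HS}^2,\qquad A(z)=\sqrt{nL}\;\mathcal U^*Y_0(z).
\]
Given $\mathcal F$, the remaining rows of $\sqrt{nL}\,Y(z)$ are $A(z)$ plus a standard Gaussian matrix.

\begin{lemma}\label{init}
On an $\mathcal F$-measurable event of overwhelming probability, for all $z,z'\in\mathcal D$,
\[
\|A(z)\|\le\theta^2\sqrt K,\qquad D_K(z,z')=(1+o(1))\hat\rho\,|z-z'|^2,
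\]
\[
K^{-1}\|A(z)P_K(z)-A(z')P_K(z')\|_{\HS}^2\lesssim\theta^4(\hat\rho+g)|z-z'|^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $\|A(z)\|\lesssim\sqrt{nL}(L^{-16}+r)$.

Apply Lemma \ref{rect} to the rows orthogonal to $\mathcal U''$, and then to the rows in $\mathcal U''\ominus\mathcal U$ restricted to the range of $P''$. The two pseudoinverses have norms $O(L^{9/2})$ and $O(L^{49/2})$. The second group of rows has bounded norm, so the block triangular form gives $\|Y_K(1)^+\|\lesssim L^{29}$. By Lemma \ref{trans}, also $\|Y_K(1)^+B_K\|\lesssim L^{29}$.

Consequently, $Y_K(z')Y_K(z')^*$ and $Y_K(1)Y_K(1)^*$ agree as quadratic forms up to a factor $1+O(L^{29}r)$. By \eqref{D}, $D_K(1,z)\lesssim\hat\rho r^2$, and hence
\[
\|Y_K(1)^+B_K(P_K(z)-P_K(1))\|_{\HS}\lesssim L^{29}r\sqrt{\hat\rho} .
\]
The estimate for $D_K$ follows from \eqref{D}.

Lemma \ref{shrink}, applied at $z=1$ between the levels $K''$ and $K$, gives
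\[
nL\,\|\mathcal U^*BP_K(1)\|^2\lesssim nL\cdot\frac K{K''}\cdot\frac g{K'}\lesssim L^{-5}g .
\]
Split the last matrix in the statement as $A(z)(P_K(z)-P_K(z'))+(A(z)-A(z'))P_K(z')$. Its squared norm divided by $K$ is at most a constant times
\[
\theta^4D_K(z,z')+|z-z'|^2\bigl(L^{-5}g+nL\hat\rho r^2/K\bigr). \qedhere
\]
\end{proof}

\subsection{The Conservation Law}
We now condition on $\mathcal F$, on the event where all the above bounds hold.

\begin{lemma}\label{consv}
For each $p$ there is $k_0$ such that the following holds for $k_0\le k\le K$. Almost surely $Y_k$ has full rank on $\mathcal D$. For $z,z'\in\mathcal D$ and $d=(\hat\rho+g)|z-z'|^2$,
\[
\bigl\|D_k(z,z')-\hat\rho|z-z'|^2\bigr\|_p\lesssim_p(k^{-1/2}+o(1))\,d+d^2/k .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Crude bounds.} If $P$ is a complex projection of rank $k$, then $\operatorname{Re}P\ge P/2$ has at least $k$ eigenvalues $\ge1/2$. By Anderson's inequality, $k/|P\zeta+b|^2$ therefore has bounded moments of any given order once $k$ is large. This is uniform in $b$, for real or complex standard Gaussian $\zeta$.

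The squared Hilbert--Schmidt norm of a pseudoinverse is the sum of the inverse squared distances of each row from the others. Apply this to the new rows on $\ker Y_K(z)$, and use Lemma \ref{trans}. We find that $\|Y_k(z)^+\|$ and $\|Y_k(z)^+B_k\|$ have $L^{4p}$ norms $n^{O(1)}$. A loss of rank would make $\int_{\mathcal D}\|Y_k^+\|^2$ infinite, so it almost surely does not occur. By \eqref{D}, events of overwhelmingly small probability contribute $o(d)$ to the estimate.

\emph{Step 2: One row.} Reveal the flag along with the rows. At level $k$ write $z_1=z$, $z_2=z'$, $P_i=P_k(z_i)$, $D=D_k(z,z')$, and
\[
\Lambda_i=P_iA(z_i)^*|_{\mathcal U_k},\qquad F=\Lambda_1-\Lambda_2,\qquad\mu=\|F\|_{\HS}^2/k .
\]
Stop if some $\|\Lambda_i\|>\theta\sqrt k$. By Lemma \ref{shrink}, w.o.p. we never stop.

The next row is given by a uniform unit vector $u\in\mathcal U_k$ and an independent standard Gaussian vector $\zeta$. With $x_i=P_i\zeta+\Lambda_iu$ and $e_i=x_i/|x_i|$, the new projections are $P_i-e_ie_i^*$. Below, $D',F',\mu'$ refer to level $k-1$, expectations are conditional on the past, and $O_*$ denotes a bound in $L^{p'}$ for a large fixed $p'$. Put $\varepsilon=k^{-1/2}+\theta$. Then
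\[
k/|x_i|^2=1+O_*(\varepsilon),\qquad\E|Fu|^2=\mu,\qquad|Fu|^2=O_*(\mu).
\]

Let $y=x_1-x_2=(P_1-P_2)\zeta+Fu$. Since $D=k-\Tr P_1P_2$,
\[
D'-D=q-\frac{|(1-P_2)y|^2}{|x_1|^2}-\frac{|(1-P_1)y|^2}{|x_2|^2},
\]
where
\[
q=1-|e_1^*e_2|^2=\frac{|y|^2-|x_1^*y|^2/|x_1|^2}{|x_2|^2}.
\]
We have $|y|^2=O_*(D+\mu)$, $\E|y|^2=2D+\mu$ and $\E|(1-P_i)y|^2=D+O(\mu)$. Since $\Tr P_1(P_1-P_2)=D$, we also have $x_1^*y=D+O_*(\varepsilon\sqrt{k(D+\mu)})$. The terms of order $D/k$ cancel. Using $D\le k$, we get
\begin{equation}\label{Dstep}
\E(D'-D)=-\frac{D^2}{k^2}+O\Bigl(\frac{\varepsilon D+\mu}k\Bigr),\qquad D'-D=O_*\Bigl(\frac{D+\mu}k\Bigr).
\end{equation}

Next,
\[
F'=(1-e_1e_1^*)F(1-uu^*)-(e_1e_1^*-e_2e_2^*)\Lambda_2(1-uu^*).
\]
The squared Hilbert--Schmidt norms of the two terms are at most $k\mu-|Fu|^2$ and $2q\theta^2k$. Their inner product has modulus at most $\sqrt q\,|F(1-uu^*)\Lambda_2^*e_2|$. Here $q=O_*((D+\mu)/k)$. The last factor is $O_*(\theta\sqrt{k\mu})$, because $|F\Lambda_2^*x_2|=O_*(\theta k\sqrt\mu)$ and $\|\Lambda_2\|\le\theta\sqrt k$. Therefore
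\begin{equation}\label{mustep}
\mu'\le\mu+\frac{\mu-|Fu|^2+O_*(\theta(D+\mu))}{k-1}.
\end{equation}

\emph{Step 3: Summation.} Let $V=D+\mu/\sqrt\theta$. By \eqref{Dstep} and \eqref{mustep}, $V'-V$ is bounded above by a variable which is $O_*(V/k)$ and has mean at most $C(k^{-1/2}+\sqrt\theta)V/k$. Hence, for integer $p$,
\[
\E V'^{2p}\le V^{2p}\bigl(1+C_p(k^{-1/2}+\sqrt\theta)/k\bigr).
\]
Now $\sqrt\theta\log n\to0$, and initially $V\lesssim d$ by Lemma \ref{init}. So $\|V\|_{2p}\lesssim d$ at all levels.

Finally, sum \eqref{Dstep} from $K$ down to $k$. In $L^p$ the conditional means contribute $O(d^2/k+(k^{-1/2}+\sqrt\theta\log n)d)$. By Burkholder's inequality the martingale part contributes $O(k^{-1/2}d)$.
\end{proof}

\subsection{Proof of Theorem \ref{gd}}
\emph{Step 1: The value of $\hat\rho$, and moments.} Fix a large $k$. Up to a constant factor,
\[
|\det Y(z)|^2=\det(Y_k(z)Y_k(z)^*)\,e^{b(z)},
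\]
where $e^{b(z)}$ is the squared modulus of the determinant of the last $k$ rows of $\sqrt{nL}\,Y(z)$ on $\ker Y_k(z)$. These rows form a shifted Gaussian matrix. The shift has norm at most $\sqrt k$ w.o.p., and at most $\sqrt n$ always. Writing the determinant as a product of distances gives $\|b(z)\|_p\le C_{k,p}$. Also
\[
\partial\bar\partial\log\det(Y_kY_k^*)=\|Y_k^+B_kP_k\|_{\HS}^2=\lim_{z'\to z}D_k(z,z')/|z-z'|^2 .
\]
Let $f$ be smooth and supported in $\mathcal D$. Green's formula and Lemma \ref{consv} give, for the zeros $\lambda$ of $\det Y$ and conditionally on $\mathcal F$,
\begin{equation}\label{PL}
\Bigl\|\sum_\lambda f(\lambda)-\frac{\hat\rho}\pi\int f\Bigr\|_p\le C_p(k^{-1/2}+o(1))(\hat\rho+g)\int|f|+C_{k,p}\int|\Delta f| .
\end{equation}

Take $f(z)=f_0((z-1)/r)$, where $f_0\ge0$ is a fixed bump function. We can also compute this statistic as $\frac1{4\pi}\int\Delta f\,\Phi(Y(z),0)$. By \eqref{reg} and (F7), replacing $0$ by $\sqrt g/n$ costs $O(\sqrt g\log^2n)$ w.o.p. Lemmas \ref{pot} and \ref{dens} then give, w.o.p.,
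\[
\sum_\lambda f(\lambda)=(1+o(1))\frac\rho\pi\int f+O(g^{5/6}).
\]
Since $gr^2=g^{9/10}$, comparison with \eqref{PL} for arbitrarily large $k$ shows that w.o.p.
\[
\hat\rho=(1+o(1))\rho .
\]
Taking $f$ on the scale $\rho^{-1/2}$ in \eqref{PL} now gives the moment bounds. On the exceptional event we use that there are only $n$ zeros.

\emph{Step 2: The shape of the kernel.} Let $k=k_n\to\infty$ with $k\le\log\log L$, and write $P(w)=P_k(1+w/\sqrt\rho)$. Fix $R\ge2$. Lemma \ref{consv} and Kolmogorov's criterion show that, in probability and uniformly for $|w|,|w'|\le R$,
\[
\|P(w)-P(w')\|_{\HS}^2=2|w-w'|^2+o(1).
\]
Put $E_\pm=P(\pm w)-P(0)$. By the parallelogram law, $\|E_++E_-\|_{\HS}\to0$. Adding the two identities $E_\pm^2=E_\pm-P(0)E_\pm-E_\pm P(0)$ gives $E_+^2+E_-^2\to0$, and so $\|E_\pm\|\to0$.

The kernel at $w$ is therefore the graph of an analytic map $Z(w)=\sum_{j\ge1}w^jZ_j$ from the kernel at $0$ to its orthogonal complement. Moreover $\|Z(w)\|\to0$ and $\|Z(w)\|_{\HS}^2=|w|^2+o(1)$. Comparing the averages over $|w|=1$ and $|w|=R$, we get
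\begin{equation}\label{flat}
\|Z_1\|_{\HS}\to1,\qquad\|Z_1\|\to0,\qquad\sum_{j\ge2}R^{2j}\|Z_j\|_{\HS}^2\to0 .
\end{equation}
When $\F=\R$ the matrices $Z_j$ are real.

The zeros we seek are those of $\det(G_0+G_1Z(w)+\Lambda(w))$. Here $G_0$ and $G_1$ are independent standard Gaussian matrices over $\F$, with $G_0$ of size $k\times k$, and $\Lambda$ comes from $A$. By Lemma \ref{shrink} and analyticity, $\|\Lambda\|=O(\theta\sqrt k)$ in probability, locally uniformly. With probability tending to one we have $|\det G_0|\ge k^{-k}$, and the Gaussian terms have norm at most $k^2$. Since $\theta k^{Ck}\to0$, it suffices to study
\[
F(w)=\det(I+G_0^{-1}G_1Z(w)).
\]

\emph{Step 3: The limit.} We use an expansion in principal minors, as Vianna \cite{Via} does for ratios of two iid matrices. Put $x_i=\sqrt k\,\sigma_i(G_0)$. By invariance we may write
\begin{equation}\label{minors}
F(w)=\sum_{I\subset\{1,\dots,k\}}\det W(w)_{II}\prod_{i\in I}x_i^{-1},\qquad W(w)=\sqrt k\,G_1Z(w)V,
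\end{equation}
where $V$ is Haar distributed and $V$, $G_1$, $(x_i)$ are independent.

Given $Z$ and $V$, the rows of $W$ are independent and centered, so the minors are orthogonal. By exchangeability of the columns of $V$ and Maclaurin's inequality, for $|I|=m$,
\[
\E\bigl(|\det W(w)_{II}|^2\,\big|\,Z\bigr)=m!\,k^m\binom km^{-1}e_m(Z(w))\le m!\,\|Z(w)\|_{\HS}^{2m}.
\]
The variables $1/x_1$ are tight \cite{Edel}. By Lemma \ref{rect} and interlacing, $x_i\gtrsim i$ except with probability $Ce^{-ci}$. Hence $\sup_ii/x_i$ is tight. Since
\[
\sum_{|I|=m}\prod_{i\in I}i^{-2}\le\frac{\pi^{2m}}{(2m+1)!},
\]
the terms of \eqref{minors} with $I\not\subset\{1,\dots,\ell\}$ have a sum which tends to zero in probability as $\ell\to\infty$. This is uniform in large $n$ and, by Cauchy's formula, locally uniform in $|w|<R$.

By \eqref{flat}, the upper left $\ell\times\ell$ block of $kV^*Z_1^*Z_1V$ tends to the identity in probability. So the same block of $W(w)$ converges to $w$ times a standard Gaussian matrix over $\F$.

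Fix once and for all a sequence of values of $k$ along which $(1/x_i)_{i\ge1}$ converges in law, and take $k_n$ from this sequence. Then $F$ converges in law, locally uniformly, to a random entire function whose law depends only on $\F$. It equals $1$ at the origin, so Hurwitz's theorem gives the convergence of the zeros. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

The eigenvalues are invariant under cyclic permutations of the factors. Passing to subsequences, we may assume that $X=X_1$ has a fixed atom law $\mu$ whose covariance on the real vector space $\F$ is nondegenerate.

\emph{Step 1: A nearby law with a Gaussian component.} Let $\gamma_t$ be the centered Gaussian law on $\F$ of variance $t$, and let $\mathcal L$ be the generator of this semigroup. Let $\mu'$ be $\mu$ conditioned on a ball so large that its covariance is nondegenerate. For a large constant $C_1$ there is a compactly supported law $\nu$ with
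\begin{equation}\label{match}
C_1\int P\,d(\nu-\mu')=-\mathcal LP(0)
\end{equation}
for all real polynomials $P$ of degree at most three. Indeed, \eqref{match} prescribes a mean, a positive definite covariance and a third cumulant tensor. That tensor is a combination of cubes $v^{\otimes3}$. Each such term is realized by a two-valued variable along $v$ of arbitrarily small variance. Add independent variables of this kind, a bounded symmetric vector to complete the covariance, and the mean.

For small $t$, $\mu_0=\mu+C_1t(\nu-\mu')$ is a probability law of mean zero and variance $1-t$. Put $\tilde\mu=\mu_0*\gamma_t$. Theorem \ref{gd} applies to the iid matrix $\tilde X$ with atom law $\tilde\mu$. For smooth $\varphi$,
\[
\int\varphi\,d(\tilde\mu-\mu)=\int_0^t\!\!\int\mathcal L\varphi\,d(\mu*\gamma_u)\,du+C_1t\int\varphi*\gamma_t\,d(\nu-\mu').
\]
Expand $\mathcal L\varphi$ to first order in the first term, which uses only $\int|\xi|^2d\mu=1$. Use \eqref{match} in the second. The terms $\pm t\mathcal L\varphi(0)$ cancel, leaving
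\begin{equation}\label{swap}
\Bigl|\int\varphi\,d(\tilde\mu-\mu)\Bigr|\lesssim t\,\|\nabla^4\varphi\|_\infty .
\end{equation}

\emph{Step 2: Resolvent swapping.} Condition on $T$ satisfying \eqref{good}, and put $\eta=L^{-1/10}/n$. For a real $f\in C_c^\infty(\C)$ let
\[
\mathcal N=\frac1{4\pi}\int\Delta f(w)\,\Phi(Y_w,\eta)\,d^2w,\qquad Y_w=X-(1+w/\sqrt\rho)B .
\]
With $0$ in place of $\eta$, this would be $\int f\,d\Xi_n$. Let the atom of $X$ have law $(1-a)\mu+a\tilde\mu$, where $0\le a\le1$. These matrices are admissible. For a smooth bounded $F$ with bounded derivatives,
\[
\frac d{da}\E F(\mathcal N)=\sum_{i,j}\int\varphi_{ij}\,d(\tilde\mu-\mu),\qquad\varphi_{ij}(\xi)=\E\bigl(F(\mathcal N)\,\big|\,X_{ij}=\xi/\sqrt n\bigr).
\]
A derivative of $\Phi$ of order $m\ge1$ in one entry is $O(\max|R_{bc}|^m)$. By Lemma \ref{cons}, $\max|R_{bc}|\le L^{1/5}$ w.o.p., uniformly in $\xi$, and it is always at most $1/\eta$. Hence $\|\nabla^4\varphi_{ij}\|_\infty\lesssim n^{-2}L^{4/5}$. By \eqref{swap},
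\begin{equation}\label{gft}
\bigl|\E F(\mathcal N(X))-\E F(\mathcal N(\tilde X))\bigr|\lesssim L^{-1/5}.
\end{equation}

\emph{Step 3: Removing the regularization.} Put $\psi(w)=\Phi(Y_w,\eta)-\Phi(Y_w,0)\ge0$ and $\eta_1=L^{-1/20}/n$. If $\sigma_1(Y_w)\ge\eta_1$, then
\[
\psi(w)\le\sum_i\eta^2/\sigma_i^2\le2(\eta/\eta_1)^2\,n\eta_1s(Y_w,\eta_1).
\]
By Lemma \ref{cons}, for both $X$ and $\tilde X$,
\begin{equation}\label{psi}
\PP\bigl(\psi(w)>CL^{-1/10}\log^{10}n\bigr)\lesssim L^{-1/20}\log^{10}n .
\end{equation}
For $\tilde X$, \eqref{reg} and (F7) also give $\|\psi(w)\|_p\lesssim_p\log^{11}n$, so $\E\psi(w)\to0$. By Theorem \ref{gd} and \eqref{gft}, $\mathcal N(X)$ therefore converges in law to the integral of $f$ against the limit process of Theorem \ref{gd}.

For $X$ we argue by subharmonicity. By Cauchy--Binet, $e^{\Phi(Y_w,\eta)}$ is a sum of squared moduli of analytic functions. So $\nu_n=\frac1{4\pi}\Delta\Phi(Y_w,\eta)$ is a positive measure. By what we have just proved, its mass on each fixed disc is tight. Since $\Delta\psi\le4\pi\nu_n$, Jensen's formula bounds the average of $\psi$ over the disc of radius $b$ about $w$ by
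\[
\psi(w)+2\int\log_+\frac b{|w-w'|}\,d\nu_n(w').
\]
Sum this over a square grid of mesh $b\le1/4$ with a uniformly random offset. We obtain
\[
\int_{|w|\le R}\psi\lesssim b^2\sum_{w\in\text{grid},\ |w|\le R+b}\psi(w)+\mathcal R,
\]
where $\mathcal R\ge0$ has mean $O(b^2\nu_n\{|w|\le R+1\})$ with respect to the offset. For fixed $b$ the sum tends to zero in probability by \eqref{psi}. Letting $b\to0$, we find that $\int_{|w|\le R}\psi\to0$ in probability.

Thus $\Xi_n$ converges in distribution to a process depending only on $\F$. The case of a single Gaussian factor identifies it as $\mathrm{Gin}_\F$ \cite{Gin,BS}.

\emph{Step 4: Correlation functions for bounded $M$.} It suffices to bound $\E(\int f\,d\Xi_n)^p$ for each even $p$. The statistic is $O(n)$, so by (F1) and Markov's inequality we may assume $\|T\|,\|B\|\le n^{C}$. Now $L$ is of the order of a power of $n$.

For $\tilde X$, Step 3 gives $\|\psi(w)\|_p\to0$. For $X$, (F1) and \eqref{reg} give $\psi(w)\lesssim_A\log^{11}n$ except with probability $O(n^{-A})$. Since $\Phi(Y_w,0)-\log|\det B|^2$ is a sum of $n$ logarithmic potentials, we also have $\E\int_{|w|\le R}\psi^{2p}\lesssim n^{4p}$. With \eqref{psi}, this gives $\E\int_{|w|\le R}\psi^p\to0$. By Theorem \ref{gd}, it remains to compare the $p$-th moments of $\mathcal N(X)$ and $\mathcal N(\tilde X)$.

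Let $X'$ be $X$ with its $(i,j)$ entry erased, and let $R=R(X'-zB,\eta)$. Setting that entry equal to $x$ adds to $\Phi$ the amount
\[
\log\bigl(|1+xR_{n+j,i}|^2+|x|^2\operatorname{Im}R_{ii}\operatorname{Im}R_{n+j,n+j}\bigr).
\]
The entries of $R$ are at most $1/\eta$, and the two imaginary parts are at least $\eta/(\|X'-zB\|^2+\eta^2)$. So this amount is $\log(1+|x|^2)+O(\log(n+\|X'\|))$. As $\int\Delta f=0$, the value of one entry affects $\mathcal N$ by $O(\log(n+\|X'\|))$, uniformly in that value.

Repeating Step 2 with $F(y)=1+y^p$ and H\"older's inequality, we obtain
\[
\Bigl|\frac d{da}\E F(\mathcal N)\Bigr|\lesssim L^{-1/5}(\log n)^p\,\E F(\mathcal N).
\]
Gronwall's inequality completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{AB} G. Akemann and Z. Burda, Universal microscopic correlation functions for products of independent Ginibre matrices, \emph{J. Phys. A} 45 (2012).
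\bibitem{BS} A. Borodin and C. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, \emph{Comm. Math. Phys.} 291 (2009).
\bibitem{CW} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$, \emph{Math. Res. Lett.} 8 (2001).
\bibitem{CJP} R. Chaudhuri, V. Jain and N. Pillai, Universality and least singular values of random matrix products: a simplified approach, arXiv:2007.03595.
\bibitem{Dar} J. Darroch, On the distribution of the number of successes in independent trials, \emph{Ann. Math. Statist.} 35 (1964).
\bibitem{DY} S. Dubova and K. Yang, Bulk universality for complex eigenvalues of real non-symmetric random matrices with i.i.d. entries, arXiv:2402.10197.
\bibitem{Edel} A. Edelman, Eigenvalues and condition numbers of random matrices, \emph{SIAM J. Matrix Anal. Appl.} 9 (1988).
\bibitem{Eld} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
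\bibitem{EPRSY} L. Erd\H os, S. P\'ech\'e, J. Ram\'irez, B. Schlein and H.-T. Yau, Bulk universality for Wigner matrices, \emph{Comm. Pure Appl. Math.} 63 (2010).
\bibitem{Ess} C.-G. Esseen, On the concentration function of a sum of independent random variables, \emph{Z. Wahrsch. Verw. Gebiete} 9 (1968).
\bibitem{Gin} J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, \emph{J. Math. Phys.} 6 (1965).
\bibitem{GS} M. Goldstein and W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001).
\bibitem{GNT} F. G\"otze, A. Naumov and A. Tikhomirov, On local laws for non-Hermitian random matrices and their products, arXiv:1708.06950.
\bibitem{GT} F. G\"otze and A. Tikhomirov, On the asymptotic spectrum of products of independent random matrices, arXiv:1012.2710.
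\bibitem{HL} U. Haagerup and F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, \emph{J. Funct. Anal.} 176 (2000).
\bibitem{KOV} P. Kopel, S. O'Rourke and V. Vu, Random matrix products: universality and least singular values, \emph{Ann. Probab.} 48 (2020).
\bibitem{Kri} M. Krishnapur, From random matrices to random analytic functions, \emph{Ann. Probab.} 37 (2009).
\bibitem{LW} D.-Z. Liu and Y. Wang, Phase transitions for infinite products of large non-Hermitian random matrices, arXiv:1912.11910.
\bibitem{MO} A. Maltsev and M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.
\bibitem{Nem} Y. Nemish, Local law for the product of independent non-Hermitian matrices with independent entries, arXiv:1512.03117.
\bibitem{OS} S. O'Rourke and A. Soshnikov, Products of independent non-Hermitian random matrices, \emph{Electron. J. Probab.} 16 (2011).
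\bibitem{Oreal} M. Osman, Bulk universality for real matrices with independent and identically distributed entries, arXiv:2402.04071.
\bibitem{Osparse} M. Osman, Bulk universality for sparse complex non-Hermitian random matrices, arXiv:2508.03631.
\bibitem{RebV} E. Rebrova and R. Vershynin, Norms of random matrices: local and global problems, \emph{Adv. Math.} 324 (2018).
\bibitem{RudV} M. Rudelson and R. Vershynin, The Littlewood--Offord problem and invertibility of random matrices, \emph{Adv. Math.} 218 (2008).
\bibitem{vSW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, arXiv:1906.10677.
\bibitem{TVcirc} T. Tao and V. Vu, Random matrices: the circular law, \emph{Commun. Contemp. Math.} 10 (2008).
\bibitem{TVsm} T. Tao and V. Vu, Smooth analysis of the condition number and the least singular value, \emph{Math. Comp.} 79 (2010).
\bibitem{TVsv} T. Tao and V. Vu, Random matrices: the distribution of the smallest singular values, \emph{Geom. Funct. Anal.} 20 (2010).
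\bibitem{TVloc} T. Tao and V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, \emph{Ann. Probab.} 43 (2015).
\bibitem{Via} G. Vianna, Hard-edge determinant fields and second-moment universality for random matrix ratios, arXiv:2608.27641.
\end{thebibliography}

\end{document}
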